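# Relaxation to the ground state for the cubic Schrödinger equation with an attractive Coulomb potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of small radial $H^1$ solutions of the cubic Schrödinger equation on $\mathbb R^3$ with an attractive Coulomb potential, when the energy per unit mass lies a fixed amount below the first excited level. Every such solution resolves in $\dot H^1$ into a nonlinear ground state and linear radiation. In particular, small ground states are asymptotically stable under radial perturbations, although the Coulomb Hamiltonian has infinitely many eigenvalues. We make no spectral hypothesis: the Fermi golden rule is proved for all modes.

## 1. Introduction

We study
$$i\partial_tu=Hu+\lambda|u|^2u,\qquad H=-\Delta-\frac2{|x|},\qquad x\in\mathbb R^3,\quad\lambda=\pm1.\tag{1}$$
Any attractive potential $-K/|x|$ reduces to this one by scaling. The equation is locally well posed in $H^1$ [MZZ] and conserves
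$$M(u)=\|u\|_2^2,\qquad \mathcal E(u)=\tfrac12\langle Hu,u\rangle+\tfrac\lambda4\|u\|_4^4 .$$
The eigenvalues of $H$ are $E_n=-1/n^2$, $n\ge1$. Let $\phi$ be the normalized ground state and $P_c$ the projection onto the continuous spectral subspace. Nonlinear ground states $e^{i\Omega(\alpha)t}Q_\alpha$, with $Q_\alpha=\alpha\phi+O(\alpha^3)>0$, bifurcate from $E_1$ (see §5).

**Previous results.** For the repulsive Coulomb potential, Miao, Zhang and Zheng [MZZ] proved defocusing scattering using Mizutani's Strichartz estimates [Mi]. Hamano and Ikeda [HI] treated a focusing problem. For the attractive potential, [MZZ] proved global existence and left the long-time behaviour open, even for small data. Later work concerns existence, uniqueness, orbital stability and instability of standing waves [Di, Fu, FO, LZ]. Gao, Jia and Zhang [GJZ] recently showed that $e^{-itH}P_c$ has the sharp $L^1\to L^\infty$ decay rate $|t|^{-1}$. For the Hartree nonlinearity, Lenzmann and Lewin [LL] conjectured that all weak limits of a solution are stationary states, and proved time-averaged bounds on the local mass.

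Relaxation to standing waves is well understood for short-range potentials with *finitely many* eigenvalues [SW, TY, Ts, GNT, CM]. For example, Cuccagna and Maeda [CM] treat all small $H^1$ data, assuming nonresonance of the eigenvalues and a Fermi golden rule. That theory does not apply to (1). Here the eigenvalues accumulate at the continuum, they are resonant (for instance $E_5+E_{35}=2E_7$), and the linear decay is not integrable.

**Theorem 1.** *Let $\lambda=\pm1$ and $\kappa>0$. There are $\epsilon_0,C_\kappa>0$ with the following property. Suppose $u_0\in H^1(\mathbb R^3)$ is radial and*
$$0<\|u_0\|_{H^1}\le\epsilon_0,\qquad 2\mathcal E(u_0)\le (E_2-\kappa)M(u_0).\tag{2}$$
*Then the solution of (1) is global, and there are real $C^1$ functions $\alpha>0$ and $\theta$ such that*
$$\int_{\mathbb R}\|u(t)-e^{i\theta(t)}Q_{\alpha(t)}\|_{L^6}^4\,dt\le C_\kappa .\tag{3}$$
*Moreover, there are $\alpha_\pm>0$ and $u_\pm\in P_cH^1$ such that, as $t\to\pm\infty$, we have $\alpha(t)\to\alpha_\pm$, $\dot\theta(t)\to\Omega(\alpha_\pm)$, and*
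$$\big\|\nabla\big(u(t)-e^{i\theta(t)}Q_{\alpha_\pm}-e^{-itH}u_\pm\big)\big\|_{L^2}\to0.\tag{4}$$
*In particular $e^{-i\theta(t)}u(t)\to Q_{\alpha_\pm}$ weakly in $H^1$ and strongly in $L^p$ for $2<p\le6$.*

To our knowledge this is the first asymptotic stability theorem for a nonlinear Schrödinger equation whose linear part has infinitely many eigenvalues. It proves the analogue for (1) of the Lenzmann–Lewin conjecture in the radial class (2).

**Remarks.**

1. *Asymptotic stability.* Since $2\mathcal E(Q_\alpha)/M(Q_\alpha)\to-1$, condition (2) holds near every small $Q_\alpha$. The conclusion gives $M(Q_{\alpha_\pm})\le M(u_0)$ and $\mathcal E(Q_{\alpha_\pm})\le\mathcal E(u_0)$. Along the branch $M$ increases and $\mathcal E$ decreases, so $\alpha_\pm\to\alpha$ as $u_0\to Q_\alpha$. Condition (2) also allows most of the initial mass to lie in excited states.
2. *The threshold $E_2$ is sharp.* The construction in §5 also gives small standing waves bifurcating from $E_2$, with $2\mathcal E/M\to E_2$. So the theorem fails if $E_2-\kappa$ is replaced by $E_2+\kappa$.
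3. *Limitations.* The proof uses both radial symmetry and smallness. We do not prove convergence of the remainder in $L^2$: we do not exclude that some mass drifts to infinity with vanishing kinetic energy.

**Method.** The damping mechanism is the nonlinear Fermi golden rule of Sigal [Si] and Soffer–Weinstein [SW]. We implement it without normal forms, in three steps.

- An $L^4$-in-time observability estimate, uniform through the threshold, controls a radial wave by its value at the nucleus (§3).
- Boundedness of the mass controls the part of the nonlinearity that radiates (§7).
- Near the nucleus all high eigenfunctions have almost the same shape and frequency. They therefore radiate as a single mode (§4), and a finite induction completes the estimate.

We use the modulation coordinates of [GNT]. Looking at the edge of the time spectrum is inspired by Komech's use of the Titchmarsh theorem [KK]. The exponent $3/4$ below is familiar from zero-energy resolvent estimates [FS].

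## 2. Coulomb waves

All functions are radial. We drop the factor $4\pi$ and use the measure $r^2dr$, so that $\phi=2e^{-r}$. Reduced functions such as $v=rw$ are measured with $dr$. We write $L^pY=L^p(\mathbb R_t;Y)$. The radial Sobolev inequalities give
$$\|\langle r\rangle^{2/3}f\|_6+\|(r^{1/2}+r)f\|_\infty\lesssim\|f\|_{H^1}\simeq\|rf\|_{H^1(0,\infty)}.\tag{5}$$

Put $D=i\partial_t$, $\hat w(E)=\int e^{itE}w\,dt$ and $\operatorname{sp}w=\operatorname{supp}\hat w$. If $\operatorname{sp}w\subset[E-\delta,E+\delta]$, Bernstein's inequality gives $\|(D-E)w\|_{L^pY}\lesssim\delta\|w\|_{L^pY}$.

If $(D-H)w=F$, then $v=r\hat w(E)$ and $g=r\hat F(E)$ satisfy
$$v''+k^2v=g,\qquad v(0)=0,\qquad k^2=E+2/r.\tag{6}$$
The quantity $\mathsf e=|v'|^2+k^2|v|^2$ obeys
$$\mathsf e'=-2|v|^2/r^2+2\operatorname{Re}(g\bar v').\tag{7}$$

Let $\psi_E$ be the regular solution of $H\psi_E=E\psi_E$ with $\psi_E(0)=1$. If $E\ge0$ or $E=E_n$, then for $v=r\psi_E$ the function $\mathsf e$ decreases from $1$ to a nonnegative limit. Hence
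$$\int_0^\infty\psi_E^2\,dr\le\tfrac12,\qquad|\psi_E|\le1.\tag{8}$$
For the second bound, note that $|v'|\le1$ where $k^2\ge0$. Where $k^2<0$, the function $v^2$ is convex and integrable, hence decreasing.

For $E>0$, the bound $\mathsf e\le1$ and the equation $(r^2\psi_E')'=-r^2k^2\psi_E$ give
$$|r\psi_E|\le E^{-1/2},\qquad|\psi_E'|\le\min(2/r,1+Er)\lesssim\min(1/r,\langle E\rangle^{1/2}).\tag{9}$$

We use the classical eigenfunction expansion [Ti, DR]. On radial functions the $E_n$ are simple, and $f\mapsto\langle f,\psi_E\rangle$ extends to a partial isometry onto
$$L^2\Big((0,\infty),\ \frac{2\,dE}{1-e^{-2\pi/\sqrt E}}\Big).\tag{10}$$
Its initial space is $P_cL^2$, and it turns $H$ into multiplication by $E$.

For $L\ge1$ define $\rho_L=\min(\langle r\rangle,L^{3/4})$. Then
$$\|\langle r\rangle^{1/4}/\rho_L\|_{L^2(0,L)}\lesssim1.\tag{11}$$

**Lemma 2.** *Let $v$ solve (6) with $|E|\le2$, and put $A(r)=|v'(0)|+\int_0^r\langle s\rangle^{1/4}|g|\,ds$.*

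*(a) For $r\le\ell$ we have $|v|/r+|v'|\le C_\ell A(r)$.*

*(b) If $r\ge1$ and $Er\ge-1$, then $k|v|^2+k^{-1}|v'|^2\lesssim A(r)^2$. In particular $|v|\lesssim r^{1/4}A(r)$.*

*(c) If $E=-1/L$, $L\ge1$ and $v\in H^2(0,\infty)$, then $\|v/\rho_L\|_2\lesssim|v'(0)|+\|\rho_Lg\|_2$.*

*Proof.* (a) Use $|v(r)|\le r\sup_{[0,r]}|v'|$ and Gronwall's inequality.

(b) On $[1,r]$ we have $k(s)^2\ge1/s$. So $f=1/k$ satisfies $|f'|\le1$ and $|f''|\le3s^{-3/2}$. The quantity $I=f\mathsf e-f'\operatorname{Re}(\bar vv')$ is therefore comparable to $k|v|^2+k^{-1}|v'|^2$. Differentiation gives
$$I'=-f''\operatorname{Re}(\bar vv')+\operatorname{Re}\,g(2f\bar v'-f'\bar v).$$
Thus $|I'|\lesssim s^{-3/2}I+s^{1/4}|g|I^{1/2}$. Apply Gronwall's inequality, starting from (a) at $s=1$.

(c) Let $Y$ denote the right side. By (11), $A(L)\lesssim Y$. Parts (a), (b) and (11) prove the estimate on $(0,L)$. They also give $\mathsf e(L)\lesssim L^{-1/2}Y^2$ and $|vv'|(L)\lesssim Y^2$.

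Now take all integrals over $(L,\infty)$, and put $B^2=\int(|v'|^2+|v|^2/(2L))$. Multiply (6) by $\bar v$, and use $2/r\le1/(2L)+2L/r^2$ and then (7):
$$B^2\le2L\int\frac{|v|^2}{r^2}+|vv'|(L)+\int|gv|\lesssim L^{1/2}Y^2+L\|g\|_{L^2(L,\infty)}B.$$
Since $\|g\|_{L^2(L,\infty)}\le L^{-3/4}Y$, we get $B\lesssim L^{1/4}Y$. Hence $\|v\|_{L^2(L,\infty)}\lesssim L^{3/4}Y$. ∎

**Lemma 3 (Fermi golden rule).** *For every $n\ge2$,*
$$\Gamma_n:=\int_0^\infty\psi_{1+2E_n}\,\psi_{E_n}^2\,e^{-r}r^2dr>10^{-3}.$$

*Proof.* Write $E=E_n<0$ and $E'=1+2E_n\in[\frac12,1)$. Put
$$y_0=1-r+\tfrac{r^2}3-\tfrac{r^3}{18},\qquad y_1=1-r+\tfrac{r^2}6.$$
On $[0,\frac54]$ we have $y_0\ge(1-r/2)^2$ and $y_1>0$. On the same interval,
$$(E-H)y_0\le-\tfrac{r^2}9\le0,\qquad(E'-H)y_1\le-\tfrac{2r}3+\tfrac{r^2}6\le0.$$
The identity $(r^2(\psi_E'y_0-\psi_Ey_0'))'=-r^2\psi_E(E-H)y_0$ shows that $\psi_E/y_0$ is nondecreasing as long as $\psi_E>0$. The same holds for $\psi_{E'}/y_1$. Thus
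$$\psi_E\ge(1-r/2)^2,\qquad\psi_{E'}\ge y_1\qquad\text{on }[0,\tfrac54].$$

The weight $r^2y_1(r)(1-r/2)$ on $[0,1]$ has mass $7/90$ and mean $31/49<0.64$. The function $(1-r/2)^3e^{-r}$ is convex and decreasing there. By Jensen's inequality, the contribution of $[0,\frac54]$ to $\Gamma_n$ is at least
$$\tfrac7{90}(0.68)^3e^{-0.64}>0.0128.$$

Next let $v=r\psi_{E'}$. For $r\ge1$, (7) gives $\mathsf e\le1-2\int_0^1y_1^2\,dr=4/15$. Since $v(\frac54)>0$, for $r\ge\frac54$ we obtain
$$-re^{-r}v\le\sqrt{\tfrac4{15}}\;re^{-r}\min\Big\{r-\tfrac54,\ \big(\tfrac12+\tfrac2r\big)^{-1/2}\Big\}\le\sqrt{\tfrac4{15}}\cdot2e^{-2}\sqrt{\tfrac23}<0.1142.$$
Here we used the first entry of the minimum for $r\le2$, where the resulting product increases. We used the second for $r\ge2$, where the resulting product decreases. Finally, (8) gives
$$\int_{5/4}^\infty\psi_E^2\,dr\le\tfrac12-\int_0^{5/4}(1-r/2)^4dr<0.103.$$
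Therefore $\Gamma_n>0.0128-0.1142\cdot0.103>10^{-3}$. ∎

## 3. Observability from the nucleus

**Proposition 4.** *Let $w\in L^2H^1$ satisfy $\operatorname{sp}w\subset[-\frac13,\frac13]$ and $F=(D-H)w\in L^2L^2$. Put $a(t)=w(t,0)$. Then, uniformly in $R\ge1$,*
$$\|w\|_{L^4L^6(r\le R)}\lesssim Y:=\|a\|_{L^4}+\|\rho_RF\|_{L^4L^2}.$$

*Proof.* The equation and the bounded spectrum give $w\in L^pH^2$ for all $p\ge2$, so $a$ is well defined. Put $v=rw$ and $g=rF$, so that
$$v''=g-Dv-2v/r.\tag{12}$$
Let $J_1=[0,1]$, and $J_S=[S/2,S]$ for $S=2,4,\dots$. We claim that for $S\le2R$,
$$\|v\|_{L^4(\mathbb R\times J_S)}\lesssim S^{5/8}\log(2S)\,Y.\tag{13}$$

Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Let $\chi_\mu^\pm$ be the parts of $\chi(E/(2\mu))-\chi(E/\mu)$ supported in $\pm E>0$. On $\operatorname{sp}w$,
$$1=\chi(SE)+\sum_{\mu\text{ dyadic},\ 1/S\le\mu\le1/2}(\chi_\mu^++\chi_\mu^-).$$
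It suffices to bound each of these $O(\log 2S)$ pieces by $S^{5/8}Y$.

*Step 1: classically allowed pieces.* Let $m=\chi_\mu^+$, or let $m=\chi(S\,\cdot)$ and $\mu=1/S$. Variation of constants gives
$$\hat v(E,r)=r\psi_E(r)\hat a(E)+\int_0^r\mathcal G_E(r,s)\hat g(E,s)\,ds.$$
For $E\in\operatorname{supp}m$ and $r\le S$ we have $Er\ge-1$ and $k^2\gtrsim\mu$. Lemma 2(a),(b) gives
$$|r\psi_E(r)|+\langle s\rangle^{-1/4}|\mathcal G_E(r,s)|\lesssim\min(\mu^{-1/4},\langle r\rangle^{1/4}).$$
The $E$-derivatives of $r\psi_E$ and $\mathcal G_E$ solve (6) with zero initial data and sources $-r\psi_E$ and $-\mathcal G_E$. The same lemma gives
$$|\partial_E(r\psi_E)|+\langle s\rangle^{-1/4}|\partial_E\mathcal G_E|\lesssim\mu^{-1/4}S^{3/2}.$$

Fix $r\le S$. By (11), $m(D)v(\cdot,r)$ is obtained from the $\mathbb C\oplus L^2$-valued function $(a,\rho_Sg)$ by a Fourier multiplier whose Hilbert-space-valued symbol $\mathfrak m$ satisfies
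$$\|\mathfrak m\|\lesssim\mu^{-1/4},\qquad\|\mathfrak m'\|\lesssim\mu^{-1/4}S^{3/2},\qquad|\operatorname{supp}\mathfrak m|\lesssim\mu.$$
Its norm on $L^2_t$ is $O(\mu^{-1/4})$. Its norm on $L^\infty_t$ is at most
$$\|\check{\mathfrak m}\|_{L^1}\lesssim\|\mathfrak m\|_{L^2}^{1/2}\|\mathfrak m'\|_{L^2}^{1/2}\lesssim\mu^{1/4}S^{3/4}.$$
Interpolation gives $\|m(D)v(\cdot,r)\|_{L^4_t}\lesssim S^{3/8}Y$. Integrating in $r$ gives $S^{5/8}Y$.

*Step 2: trapped pieces.* Let $L=1/\mu\in[2,S]$, and let $y,a_\mu,g_\mu$ be the images of $v,a,g$ under $\chi_\mu^-(D)$. Then $\|a_\mu\|_{L^4}+\|\rho_Lg_\mu\|_{L^4L^2}\lesssim Y$.

We localize in time to a large multiple of the Kepler period. Fix a Schwartz function $\zeta$ with $\zeta(0)=1$ and $\operatorname{sp}\zeta\subset[-1,1]$. Put $\tau=\Lambda L^{3/2}$ with $\Lambda\ge4$, and $\zeta_s(t)=\zeta((t-s)/\tau)$. The function $\zeta_sy$ solves (12) with source $\zeta_sg_\mu+i\dot\zeta_sy$. Its spectrum lies in $[-3\mu,-\mu/4]\cap[-1,0]$. Lemma 2(c) and Plancherel's theorem give
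$$\|\zeta_sy/\rho_L\|_{L^2L^2}\lesssim\mathcal N(s):=\|\zeta_sa_\mu\|_{L^2}+\|\zeta_s\rho_Lg_\mu\|_{L^2L^2}+L^{3/4}\|\dot\zeta_sy\|_{L^2L^2}.$$
Integrating $\frac d{dt}\|\zeta_sy\|_2^2$ over $(-\infty,s]$ then gives $\|y(s)\|_2^2\lesssim\mathcal N(s)^2$. By Young's convolution inequality,
$$\|y\|_{L^4L^2}\lesssim\|\mathcal N\|_{L^4}\lesssim\tau^{1/2}Y+\Lambda^{-1/2}\|y\|_{L^4L^2}.$$
Fixing $\Lambda$ large, we get $\|y\|_{L^4L^2}\lesssim L^{3/4}Y$.

On $r\ge L/2$, equation (12) and Bernstein's inequality now give $\|y''\|_{L^4L^2(r\ge L/2)}\lesssim L^{-1/4}Y$. The half-line inequality $\|y\|_4\lesssim\|y\|_2^{7/8}\|y''\|_2^{1/8}$ yields $\|y\|_{L^4(\mathbb R\times J_S)}\lesssim L^{5/8}Y$. This proves (13).

*Step 3: summation.* By Bernstein's inequality, $Dv$ also satisfies (13). On a unit interval $I\subset[1,\infty)$, equation (12) gives
$$\|v\|_{L^6(I)}\lesssim\|v\|_{L^4(I)}+\|Dv\|_{L^4(I)}+\|g\|_{L^2(I)}.$$
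Since $|w|^6r^2=|r^{-2/3}v|^6$, we obtain for $S\ge2$
$$\|w\|_{L^4L^6(J_S)}\lesssim S^{5/8-2/3}\log(2S)\,Y.$$
This is summable in $S$. On $J_1$, apply Lemma 2(a) with $E=0$ to (12). It gives $\sup_{J_1}|w|\lesssim|a|+\|g-Dv\|_{L^1(J_1)}$, which is $O(Y)$ in $L^4_t$. ∎

## 4. The radiation operator

Fix $\beta\in C_c^\infty(\frac13,2)$ equal to $1$ on $[\frac12,1]$. Define scalar functions of time by
$$\widehat{\mathcal Rf}(E)=\beta(E)\langle\hat f(E),\psi_E\rangle,\qquad\mathcal B(f_1,f_2)=e^{it}\mathcal R(e^{-it}\phi f_1f_2).$$
By (9), Plancherel's theorem and Hölder's inequality,
$$\|\mathcal Rf\|_{L^2}\lesssim\|\langle r\rangle^{2/3}f\|_{L^2L^2},\qquad\|\mathcal B(f_1,f_2)\|_{L^2}\lesssim\prod_{j=1,2}\|e^{-r/4}f_j\|_{L^4L^6}.\tag{14}$$
Also $\operatorname{sp}\mathcal B(f_1,f_2)\subset\operatorname{sp}(f_1f_2)$. The operator $\mathcal R$ annihilates functions with spectrum in $(-\infty,\frac13]$. It also annihilates functions $c(t)\phi$, because $\langle\phi,\psi_E\rangle=0$ for $E>0$.

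Repeated use of Lemma 2 shows that each $\partial_E^j\psi_E$ grows at most polynomially in $r$, uniformly for $0\le E\le2$. So $f\mapsto\mathcal R(\phi f)$ is convolution with a Schwartz function of $t$ with values in $L^{3/2}$. Consequently, for bounded Lipschitz $c(t)$,
$$\|\mathcal R(c\phi f)-c\,\mathcal R(\phi f)\|_{L^2}\lesssim\|\dot c\|_\infty\|f\|_{L^2L^3}.\tag{15}$$

**Lemma 5.** *There is an absolute $\delta\in(0,\frac1{100})$ with the following property. If $w,F$ are as in Proposition 4 and $\operatorname{sp}w\subset[E_n-\delta,E_n+\delta]$ for some $n\ge2$, then*
$$\|w\|_{L^4L^6}^2\lesssim\|\mathcal B(w,w)\|_{L^2}+\mathrm{err}^2,\qquad\mathrm{err}:=\|\rho_RF\|_{L^4L^2}+\|w\|_{L^4L^6(r>R)}.$$

For large $n$ this interval contains infinitely many eigenvalues and part of the continuum.

*Proof.* Put $\psi=\psi_{E_n}$ and $d=\|e^{-r/4}(w-a\psi)\|_{L^4L^6}$. The function $w-a\psi$ vanishes at $r=0$, and
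$$(E_n-H)(w-a\psi)=F-(D-E_n)w.$$
Use Lemma 2(a) and Bernstein's inequality for $r\le\ell$, and $|\psi|\le1$ for $r>\ell$. This gives
$$d\le C_\ell\big(\delta\|w\|_{L^4L^6}+\mathrm{err}\big)+Ce^{-\ell/8}\big(\|w\|_{L^4L^6}+\|a\|_4\big).$$
By Proposition 4, $\|w\|_{L^4L^6}\lesssim\|a\|_4+\mathrm{err}$. Given $\gamma>0$, we can therefore choose $\ell$ and then $\delta$, independently of $n$, so that $d\le\gamma\|a\|_4+C_\gamma\mathrm{err}$.

Next, $\mathcal B(a\psi,a\psi)=m(D)(a^2)$, where $m(E)=\beta(1+E)\langle\phi\psi^2,\psi_{1+E}\rangle$. This symbol is Lipschitz uniformly in $n$, and $m(2E_n)=2\Gamma_n$. For small $\delta$, Lemma 3 gives $m\ge10^{-3}$ on $\operatorname{sp}(a^2)$. By Plancherel's theorem and (14),
$$\|\mathcal B(w,w)\|_{L^2}\ge10^{-3}\|a\|_4^2-Cd\,(d+\|a\|_4).$$
Taking $\gamma$ small proves the lemma. ∎

## 5. Modulation

**Ground states.** Put $Q_\alpha=\alpha\phi+\alpha^3q$ with $q\perp\phi$ real, and $\Omega=1+\alpha^2\Omega_1$. The equation $(H+\Omega)Q_\alpha+\lambda Q_\alpha^3=0$ becomes
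$$(H+1)q+\Omega_1(\phi+\alpha^2q)+\lambda(\phi+\alpha^2q)^3=0.$$
The resolvent of $H$ preserves polynomial weights, by commutation. So does the reduced resolvent at $-1$, by a contour integral. The implicit function theorem therefore gives $q$, in the algebra $\langle r\rangle^{-3}H^2$, and $\Omega_1\in\mathbb R$ as smooth functions of $\alpha^2$. For small $\alpha>0$, the number $-\Omega$ is the lowest eigenvalue of $H+\lambda Q_\alpha^2$, so $Q_\alpha>0$. Primes on $Q=Q_\alpha$ and $\Omega$ denote $\alpha$-derivatives.

**Consequences of (2).** Put $\epsilon=\|u_0\|_2$. From now on constants may depend on $\kappa$.

Since $\mathcal E<0$, the Hardy and Gagliardo–Nirenberg inequalities give $\|\nabla u\|_2\lesssim\epsilon+\epsilon\|\nabla u\|_2^2$. By continuity $\|u(t)\|_{H^1}\lesssim\epsilon$, and $u$ is global. Also
$$\langle Hu,u\rangle\ge-\tfrac14M(u)-\tfrac34|\langle u,\phi\rangle|^2.$$
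With (2) this gives $\frac34|\langle u,\phi\rangle|^2\ge\kappa\epsilon^2-C\epsilon^4$. Hence $|\langle u(t),\phi\rangle|\simeq\epsilon$ for all $t$.

**Coordinates.** Write $u=e^{i\theta}Q_\alpha+\eta$ and $\xi=e^{-i\theta}\eta=\xi_1+i\xi_2$. We impose
$$\langle\xi_1,Q\rangle=\langle\xi_2,Q'\rangle=0.\tag{16}$$
Put $z=\alpha e^{i\theta}$ and write $Q'=\phi+\alpha^2q_1$. Then $\eta=u-z(\phi+|z|^2q)$, and (16) reads
$$z=\langle u,\phi\rangle+\tfrac12|z|^2\langle\eta,q+q_1\rangle+\tfrac12z^2\langle\bar\eta,q-q_1\rangle.$$
This determines $z$ as a smooth function of small $u\in H^{-1}$. Since $u\in C^1(\mathbb R;H^{-1})$, we obtain $C^1$ functions $\alpha,\theta$ with
$$\alpha\simeq\epsilon,\qquad\|\eta\|_{H^1}\lesssim\epsilon,\qquad|\langle\eta,\phi\rangle|\lesssim\epsilon^2\|\eta\|_6.\tag{17}$$

Put $\sigma=\dot\theta-\Omega$ and $\tilde\eta=e^{2i\theta}\bar\eta$. Then
$$(D-H)\eta=F:=\lambda V+G,\qquad V=Q^2(2\eta+\tilde\eta),\tag{18}$$
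where
$$G=e^{i\theta}(\lambda\mathsf n+\sigma Q-i\dot\alpha Q'),\qquad\mathsf n=Q(\xi^2+2|\xi|^2)+|\xi|^2\xi.$$
Differentiate (16), using $(H+\Omega+\lambda Q^2)Q=0$ and $(H+\Omega+3\lambda Q^2)Q'=-\Omega'Q$. The terms linear in $\xi$ cancel, leaving
$$\begin{aligned}\dot\alpha\langle Q-\xi_1,Q'\rangle-\sigma\langle\xi_2,Q\rangle&=\lambda\langle\operatorname{Im}\mathsf n,Q\rangle,\\ \sigma\langle Q+\xi_1,Q'\rangle-\dot\alpha\langle\xi_2,Q''\rangle&=-\lambda\langle\operatorname{Re}\mathsf n,Q'\rangle.\end{aligned}$$
By (17), the diagonal coefficients are $\alpha+O(\epsilon^3)$. The other two are $O(\epsilon^4)$ and $O(\epsilon^2)$ respectively. Therefore
$$|\dot\alpha|+\epsilon|\sigma|\lesssim\epsilon\|\eta\|_6^2.\tag{19}$$
Together with (5) and Hölder's inequality, this gives
$$\|\langle r\rangle^{2/3}G\|_2\lesssim\epsilon\|\eta\|_6^2,\qquad\|\langle r\rangle F\|_2\lesssim\epsilon^2\|\eta\|_6.\tag{20}$$
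Finally, conjugating (18) and putting $\tilde V=Q^2(2\tilde\eta+\eta)$, we get
$$(D+H+2)\tilde\eta=-2(\Omega-1)\tilde\eta-\lambda\tilde V-2\sigma\tilde\eta-e^{2i\theta}\bar G.\tag{21}$$

## 6. Positive frequencies

Let $\omega_1$ be the convolution of $\langle t\rangle^{-2}$ with a nonzero, nonnegative Schwartz function whose spectrum lies in $[-1,1]$. For $T\ge1$ put $\omega(t)=\omega_1(t/T)$. Then
$$\omega\simeq\langle t/T\rangle^{-2},\quad|\dot\omega|\lesssim\omega/T,\quad\omega(t)\lesssim\langle t-s\rangle^2\omega(s),\quad\operatorname{sp}\omega\subset[-1/T,1/T].$$
Our goal is to bound the finite quantity
$$X=\|\omega\eta\|_{L^4L^6}$$
independently of $T$. We use three elementary facts, all uniform in $T$.

**(M1)** Convolution with a kernel satisfying $\int\langle t\rangle^4\|K(t)\|dt<\infty$ is bounded for the norms $\|\omega f\|_{L^4}$, $\|\omega^2f\|_{L^2}$ and $\|f\|_{L^\infty}$.

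**(M2)** Let $P=p(D)$ with $p'\in C_c^\infty$. For Hilbert-space-valued $f$ and bounded operator-valued $b\in C^1$,
$$\|\omega^2Pf\|_{L^2}\le C_p\|\omega^2f\|_{L^2},\qquad\|\omega^2[P,b]f\|_{L^2}\le C_p\|\omega^2\dot b\|_{L^2}\|f\|_{L^\infty}.$$
Indeed, $s\check p(s)$ is a Schwartz function, and
$$[P,b]f(t)=-\int s\check p(s)\int_0^1\dot b(t-\varsigma s)\,d\varsigma\,f(t-s)\,ds.$$
This gives the second bound. Taking $b=\omega^2$ in the formula and using Plancherel's theorem gives the first.

**(M3)** Let $B$ be self-adjoint and bounded below. Suppose that $m'\in C_c^\infty$, that $m=0$ near $+\infty$, and that $\operatorname{supp}m$ has positive distance from the spectrum of $B$. If $w,f\in L^\infty L^2$ and $(D-B)w=f$, then $m(D)w=K*f$, where
$$\|\langle B\rangle^{1/2}K(t)\|\lesssim|t|^{-1/2}\langle t\rangle^{-10}.$$
This follows by dyadic decomposition from the symbol bounds $\|\langle B\rangle^{1/2}\partial_E^j(m(E)(E-B)^{-1})\|\lesssim\langle E\rangle^{-1/2-j}$.

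**Lemma 6.** *Let $p$ be smooth, zero on $(-\infty,\nu]$ for some $\nu\in(0,1)$, and equal to $1$ near $+\infty$. Put $P=p(D)$ and let $T\ge4/\nu$. If $\epsilon$ is small, independently of $p$, then*
$$\|\omega^2\langle r\rangle^{-2/3}P\eta\|_{L^2H^1}+\epsilon^{-2}\|\omega^2\langle r\rangle^2PV\|_{L^2H^1}\le C_p\,\epsilon(1+X^2).$$

*Proof.* Put $r_0=32/\nu$. Define $f$ by $f(0)=0$ and $f'=\min(1,(r_0/r)^{4/3})$. Then
$$f\le\min(r,4r_0),\qquad f'\ge\langle r\rangle^{-4/3},\qquad2(f/r)'\ge-\tfrac\nu4f'.$$
For an $H^2$ solution of (6), integrating $(f\mathsf e)'$ gives
$$\int f'|v'|^2+\big(Ef'+2(f/r)'\big)|v|^2=-2\operatorname{Re}\int fg\bar v'.$$
If $E\ge\nu/2$, the left side is at least $\int\langle r\rangle^{-4/3}(|v'|^2+\frac\nu4|v|^2)$.

Apply this at each frequency to $v=r\omega^2P\eta$. Its spectrum lies in $[\nu/2,\infty)$, and its source is
$$g=r\big(\lambda\omega^2PV+\omega^2PG+2i\omega\dot\omega P\eta\big).$$
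Define the quantities
$$A_j=\|\langle r\rangle^{-2/3}\partial_r^jv\|_{L^2L^2},\quad\tilde A=\|\omega^2P\tilde\eta\|_{L^2H^1},\quad U=\|\omega^2\langle r\rangle^2(PV,P\tilde V)\|_{L^2H^1}.$$
They are finite by (M2), which also gives $\|v\|_{L^2H^1}\le C_pT^{1/2}\epsilon$. Below, $C$ is independent of $p$. Use $f\le r$ for the first source term and $f\le4r_0$ for the other two. With (20) this gives
$$A_1^2+\tfrac\nu4A_0^2\le2A_1U+C_p\epsilon X^2A_1+C_p\epsilon^2.\tag{22}$$

For $E\ge0$, the operator $(E+H+2)^{-1}:L^2\to H^1$ is uniformly bounded. Apply $\omega^2P$ to (21), and commute $P$ with $\Omega$ using (M2) and (19). We get
$$\tilde A\le C(\epsilon^2\tilde A+U)+C_p\epsilon(1+X^2).\tag{23}$$

Since $v(t,0)=0$, Cauchy–Schwarz gives $|v(t,r)|\lesssim\langle r\rangle^{7/6}\|\langle\cdot\rangle^{-2/3}v'(t)\|_2$. Hence $\|\langle r\rangle^{-2}\omega^2P\eta\|_{L^2H^1}\le CA_1$. Multiplication by $\langle r\rangle^4Q^2$ has norm $O(\epsilon^2)$ on $H^1$. Commuting $P$ with $Q^2$ by (M2) and (19), we obtain
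$$U\le C\epsilon^2(A_1+\tilde A)+C_p\epsilon^3X^2.\tag{24}$$
For small $\epsilon$, (22)–(24) give $A_0+A_1+\tilde A+\epsilon^{-2}U\le C_p\epsilon(1+X^2)$. ∎

## 7. Proof of the space-time bound (3)

**Step 1: frequency blocks.** Take $\delta$ from Lemma 5. Fix $N\ge3$ with $2|E_N|\le\delta$, and put $h=(E_N-E_{N-1})/10\le|E_N|$. Define
$$I_j=[E_j-h,E_j+h]\quad(2\le j<N),\qquad I_N=[E_N-h,h].$$
Each $I_j$ lies within $\delta$ of $E_j$. Choose $p_j\in C_c^\infty(\operatorname{int}I_j)$, with $p_j=1$ near $E_j$ and $p_N=1$ near $[E_N,0]$. Let $p_-$ and $p_+$ be the parts of $1-\sum p_j$ supported in $E<0$ and $E>0$. Put
$$\eta_j=p_j(D)\eta,\qquad\eta_\pm=p_\pm(D)\eta,\qquad\eta_b=\sum_{j=2}^N\eta_j .$$
These cutoffs are now fixed. Take $T$ so large that Lemma 6 applies to $p_+$ and that $w_j=\omega\eta_j$ has spectrum in $I_j$. Put $w=\sum w_j$ and $X_j=\|w_j\|_{L^4L^6}$. By (M1), $X_j\lesssim X$ and $\|\eta_j\|_{L^\infty H^1}\lesssim\epsilon$.

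Let $\Pi$ be the orthogonal projection onto $\phi$. Then $(D-H-\Pi)\eta=F-\Pi\eta$, and the right side is $O(\epsilon^2\|\eta\|_6)$ in $L^2$. Since $p_-$ vanishes near the spectrum of $H+\Pi$, (M3) and (M1) give
$$\|\omega\eta_-\|_{L^4H^1}\lesssim\epsilon^2X,\qquad\|\eta_-\|_{L^\infty H^1}\lesssim\epsilon^3.\tag{25}$$
It follows that $\eta_+=\eta-\eta_b-\eta_-$ is $O(\epsilon)$ in $L^\infty H^1$. By Lemma 6 and (5), $\|\omega^2\eta_+\|_{L^2L^6}\lesssim\epsilon(1+X^2)$. Interpolating these two bounds and adding (25), we get
$$\|\omega(\eta-\eta_b)\|_{L^4L^6}\lesssim\epsilon(1+X).\tag{26}$$

**Step 2: the total radiation is bounded.** Since $e^{itH}F=D(e^{itH}\eta)$, integration by parts gives
$$\Big\|\int e^{itH}\omega^2F\,dt\Big\|_2\lesssim\epsilon .$$
The transform (10) of this integral is $\langle\widehat{\omega^2F}(E),\psi_E\rangle$. Hence $\|\mathcal R(\omega^2F)\|_{L^2}\lesssim\epsilon$. We examine the terms of $F$ using (14).

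- *Linear term.* The function $\omega^2(1-p_+(D))V$ has spectrum below $\frac13$. So Lemma 6 gives $\|\mathcal R(\omega^2V)\|_{L^2}\lesssim\epsilon^3(1+X^2)$.
- *Modulation terms.* The $\phi$-component of $\sigma Q-i\dot\alpha Q'$ is annihilated by $\mathcal R$. By (19), the rest contributes $O(\epsilon^3X^2)$.
- *Cubic term.* By (5) and (26), replacing $\eta$ by $\eta_b$ costs $O(\epsilon^2(1+X^2))$. The remaining function $|w|^2\eta_b$ has spectrum below $\frac14+3h<\frac13$, so it contributes nothing.
- *Quadratic terms.* Replacing $Q$ by $\alpha\phi$ and $\eta$ by $\eta_b$ costs $O(\epsilon^2(1+X^2))$. What remains is $\lambda\phi(\bar c\,e^{-it}w^2+2c\,e^{it}|w|^2)$, where $c=\alpha e^{i(\theta-t)}$. By (19), $|\dot c|\lesssim\epsilon^3$. So (15) moves $c$ and $\bar c$ outside $\mathcal R$ at a cost $O(\epsilon^3X^2)$. The function $e^{it}|w|^2$ has negative spectrum and drops out.

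Altogether,
$$\|\mathcal R(\omega^2F)-\lambda\bar c\,e^{-it}\mathcal B(w,w)\|_{L^2}\lesssim\epsilon^2(1+X^2).$$
Since $|c|\simeq\epsilon$, we conclude that
$$\|\mathcal B(w,w)\|_{L^2}\lesssim\Theta^2,\qquad\Theta:=1+\epsilon^{1/2}X.\tag{27}$$

**Step 3: induction over the blocks.** We have $(D-H)w_j=\omega p_j(D)F+i\dot\omega\eta_j$. Apply Lemma 5 with $R=T$. By (20), (M1) and (5),
$$\mathrm{err}\lesssim\epsilon^2X+T^{3/4}\|\dot\omega\|_{4}\,\epsilon+T^{-2/3}\|\omega\|_{4}\,\epsilon\lesssim\Theta.$$
Thus $X_j^2\lesssim\|\mathcal B(w_j,w_j)\|_{L^2}+\Theta^2$.

Put $w_{\ge j}=\sum_{l\ge j}w_l$. For $j<N$, the spectrum of $\mathcal B(w_j,w_j)$ lies below $2E_j+2h$. The spectra of all other terms of $\mathcal B(w_{\ge j},w_{\ge j})$ lie above $2E_j+8h$. For $j=N$ there are no other terms. By orthogonality and (14),
$$\|\mathcal B(w_j,w_j)\|_{L^2}\le\|\mathcal B(w_{\ge j},w_{\ge j})\|_{L^2}\le\|\mathcal B(w,w)\|_{L^2}+CX\sum_{l<j}X_l.$$
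Together with (26) and (27), this gives
$$X_j^2\lesssim\Theta^2+X\sum_{l<j}X_l,\qquad X\lesssim\Theta+\sum_{j=2}^NX_j.$$

Suppose $\vartheta=\Theta/X\le1$. Induction on $j$ gives $X_j\lesssim\vartheta^{2^{2-j}}X$. The second inequality then gives $1\lesssim\vartheta^{2^{2-N}}$. So in every case $X\le C\Theta=C(1+\epsilon^{1/2}X)$, with $C$ independent of $\epsilon$ and $T$. For small $\epsilon$ we obtain $X\le2C$. Letting $T\to\infty$ proves (3), by Fatou's lemma.

## 8. Asymptotics

Letting $T\to\infty$ also removes the weights from (25) and Lemma 6. By (20), $F\in L^4L^2$. We treat $t\to+\infty$; the other direction is identical.

**Step 1: one derivative of the source.** Put $W=\min(r,r^{2/3})$ and
$$\|f\|_*=\|W^{1/2}f\|_\infty+\|\langle r\rangle^{-2}f\|_{H^1},\qquad\|f\|_Z^2=\|\langle r\rangle^{2/3}f\|_2^2+\|W\nabla f\|_2^2.$$
We claim that $\|\eta\|_*\in L^4_t$. By (5), $\|f\|_*\lesssim\|\langle r\rangle^{-2/3}f\|_{H^1}$. This handles $\eta_-$ by (25). It handles $\eta_+$ by Lemma 6 and the $L^\infty H^1$ bound.

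For $v=r\eta_b$, use (12) and the inequality $\sup_I(|v|+|v'|)\lesssim\int_I(|v|+|v''|)$ on unit intervals. This gives
$$\|\eta_b\|_*\lesssim\sup_r\langle r\rangle^{-2/3}(|v|+|v'|)\lesssim\|\eta_b\|_6+\|D\eta_b\|_6+\|(D-H)\eta_b\|_2.$$
The right side is in $L^4_t$, which proves the claim.

The product rule, (19) and (20) give $\|G\|_Z\lesssim\|\eta\|_*^2+\|\eta\|_6^2$, so $G\in L^2Z$. Together with Lemma 6, this shows that $PF\in L^2Z$ for every $P$ allowed there.

**Step 2: the radiation converges.** Let $\Pi_\nu=\mathbf 1_{[\nu,\infty)}(H)$ with $\nu>0$. By (8) and (9), $\|\psi_E/r\|_2\le1$ and $\|W^{-1}\nabla\psi_E\|_2\lesssim\langle E\rangle^{1/4}$. Hence
$$E|\langle f,\psi_E\rangle|=|\langle\nabla f,\nabla\psi_E\rangle-2\langle f,\psi_E/r\rangle|\lesssim\langle E\rangle^{1/4}\|f\|_Z.$$
The density in (10) is $O(\langle E\rangle^{1/2})$. So for bounded intervals $I$, Plancherel's theorem gives
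$$\Big\|\Pi_\nu\int_Ie^{itH}f\,dt\Big\|_{H^1}^2\lesssim\int_\nu^\infty\langle E\rangle^{3/2}|\langle\widehat{\mathbf 1_If}(E),\psi_E\rangle|^2dE\le C_\nu\|f\|_{L^2(I;Z)}^2.$$

Choose $P$ as in Lemma 6, with symbol equal to $1$ on $[\nu/2,\infty)$. By Duhamel's formula and Step 1, $e^{itH}\Pi_\nu P\eta(t)$ converges in $H^1$.

Apply (M3) to $H$ on the range of $\Pi_\nu$. It shows that $(1-P)\Pi_\nu\eta$ is the convolution of $\Pi_\nu F\in L^4L^2$ with a kernel whose $L^2\to H^1$ norm is in $L^{4/3}_t$. So this term tends to $0$ in $H^1$.

Therefore $\Pi_\nu e^{itH}\eta(t)$ converges in $H^1$ for each $\nu>0$. The limits are consistent under the projections and bounded in $H^1$. They thus equal $\Pi_\nu u_+$ for a single $u_+\in P_cH^1$.

**Step 3: the remainder.** Put $\varrho(t)=\eta(t)-e^{-itH}u_+$. For each $\nu>0$,
$$\langle H\varrho,\varrho\rangle\le C\|\Pi_\nu\varrho\|_{H^1}^2+\nu\|\varrho\|_2^2.$$
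Hence $\limsup_{t\to\infty}\langle H\varrho,\varrho\rangle\le0$.

For a test function $f$, the function $\langle\eta(t),f\rangle$ is Lipschitz by (18) and lies in $L^4_t$ by (3). So $\eta(t)\rightharpoonup0$ in $H^1$. By absolute continuity, $e^{-itH}u_+\rightharpoonup0$ as well. The Coulomb form is compact on $H^1$, so $\int|\varrho|^2/|x|\to0$. It follows that
$$\|\nabla\varrho(t)\|_2\to0.$$

We also have $\|e^{-itH}u_+\|_6\to0$. For data in $P_cH^2$ this follows from the compact embedding $H^2_{\rm rad}\subset L^6$, and the general case follows by density. Thus $\|\eta(t)\|_p\to0$ for $2<p\le6$.

**Step 4: the parameters.** Energy conservation and Step 3 give
$$\mathcal E(u_0)=\mathcal E(Q_{\alpha(t)})+\tfrac12\langle H\eta,\eta\rangle+o(1)=\mathcal E(Q_{\alpha(t)})+\tfrac12\langle Hu_+,u_+\rangle+o(1).$$
Since $\frac d{d\alpha}\mathcal E(Q_\alpha)=-\Omega\langle Q,Q'\rangle<0$ and $\alpha(t)\simeq\epsilon$, the function $\alpha(t)$ has a limit $\alpha_+>0$. By (19), $\dot\theta\to\Omega(\alpha_+)$. This proves (4) and completes the proof of Theorem 1. ∎
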